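\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\la{\langle}
\def\ra{\rangle}
\def\cM{\mathcal{M}}
\def\cA{\mathcal{A}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cP{\mathcal{P}}
\def\cO{\mathcal{O}}
\def\wF{\widetilde F}
\def\Hom{\operatorname{Hom}}
\def\re{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Uniform Approximation by Complete Minimal Surfaces\\ with Embedded Planar Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every compact orientable minimal surface with boundary in $\R^n$, $n\ge3$, is a uniform limit of complete minimal surfaces of finite total curvature all of whose ends are embedded and planar. For $n\ge5$ these surfaces can be chosen embedded. The conformal compactification, the flux, finitely many jets and any large number of ends can be prescribed, under two conditions which are also necessary. The method answers a question of Alarc\'on and L\'opez on approximation by embeddings. It also shows that every compact Riemann surface of genus $g$ has conformal Willmore immersions into $\R^3$, in every regular homotopy class, of energy $4\pi m$ for each $m\ge 64g+52$.
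\end{abstract}

\section{Introduction}

Runge's theorem approximates holomorphic functions by rational ones, and it has two familiar forms. The poles may be placed at a few prescribed points, at the price of high order, or they may all be taken simple, at the price of being numerous. Both forms hold on compact Riemann surfaces, and one passes from the first to the second by splitting each pole.

For minimal surfaces, the counterpart of a rational function is a complete surface of finite total curvature (FTC). By the theorems of Huber \cite{Hu} and Chern--Osserman \cite{CO}, such a surface is a finitely punctured compact Riemann surface with meromorphic Weierstrass data. L\'opez \cite{Lo} proved the first form of Runge's theorem for these surfaces in $\R^3$, with control of the conformal structure and the flux. Alarc\'on, Castro-Infantes and L\'opez \cite{ACL} added interpolation, and Alarc\'on and L\'opez treated all dimensions \cite{AL} and the non-orientable case \cite{AL2}. Homotopy principles are proved in \cite{AFLa}. None of these results bounds the multiplicity of the new ends, and the approximating surfaces are only immersed. Embeddings in $\R^n$, $n\ge5$, are known when the total curvature is left free \cite{AFL,AV}. Whether they exist with FTC is asked in \cite[Section 1]{AL}.

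The counterpart of a simple pole is an embedded planar end. Surfaces with only such ends are much more rigid, because each end imposes nonlinear equations. Bryant \cite{Br1} showed that they invert to closed Willmore surfaces. In $\R^3$ they are well understood in genus zero \cite{Br1,Br2,He}, and Kusner and Schmitt \cite{KS} found four-ended examples on every torus. For higher genus, \cite{KS} points to branch points and periods as the obstacles. The existence theorems for arbitrary conformal type \cite{Ya,Pi} do not control the type of the ends.

In this paper we prove the second form of Runge's theorem for minimal surfaces. We need some notation to state it.

Throughout, $\Sigma$ is a compact connected Riemann surface of genus $g$, and $n\ge3$. A {\em region} is a nonempty, compact, smoothly bounded, possibly disconnected domain in $\Sigma$. For a conformal minimal immersion $X$ we write $\Phi_X=2\partial X$, and $p_X(\gamma)=\operatorname{Im}\int_\gamma\Phi_X$ is its flux. The form $\Phi_X$ is {\em null}: $\la\Phi_X,\Phi_X\ra=0$, where $\la\cdot,\cdot\ra$ is the standard bilinear form of $\C^n$.

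\begin{definition}
Let $M$ be a region and $E\subset M^\circ$ a finite, possibly empty, set. Then $\cM(M,E)$ is the set of conformal minimal immersions $X:M\setminus E\to\R^n$ which extend beyond $\partial M$ and for which $\Phi_X$ has a pole at every point of $E$. An end is {\em embedded planar} if the pole is double and has no residue.
\end{definition}

The condition on the poles says that $X$ is complete and of FTC. Such an $X$ is proper \cite{JM}. Let $M\ne\Sigma$, and let $W_1,\dots,W_r$ be the components of $\Sigma\setminus M$. We consider two conditions on $X\in\cM(M,E)$.
\begin{enumerate}
\item[(F)] $p_X(\partial W_j)=0$ for every $j$. Equivalently, $p_X$ is the restriction of a homomorphism $H_1(\Sigma\setminus E,\Z)\to\R^n$.
\item[(S)] Either $n\ge4$, or $n=3$ and $\Phi_X$ extends over each $W_j$ as a continuous, nowhere vanishing, null $(1,0)$-form.
\end{enumerate}
For $n=3$, (S) is one parity condition for each $W_j$. It says that the spin structure induced by $X$ extends over $W_j$.

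\begin{quote}
{\bf Theorem I (Approximation with planar ends).} {\em Let $X\in\cM(M,E)$ satisfy {\rm(F)} and {\rm(S)}. Fix a homomorphism $q:H_1(\Sigma\setminus E,\Z)\to\R^n$ extending $p_X$, a finite set $\Lambda\subset M^\circ\setminus E$, an integer $k\ge1$, a number $\epsilon>0$, and nonempty open sets $U_j\subset W_j$.

Then for all sufficiently large integers $m_1,\dots,m_r$ there are a set $E'$, consisting of exactly $m_j$ points of each $U_j$, and $Y\in\cM(\Sigma,E\cup E')$ such that:
\begin{enumerate}[\rm(i)]
\item every point of $E'$ is an embedded planar end, and $p_Y=q$;
\item $Y-X$ extends harmonically to $M$, vanishes to order $k$ on $E\cup\Lambda$, and satisfies $|Y-X|<\epsilon$ on $M$;
\item $Y$ is an embedding, provided that $n\ge5$ and $X|_\Lambda$ is injective.
\end{enumerate}
If $M$ is connected, the $W_j$ are discs and $X$ is not flat, then $\epsilon$ can be replaced by $Ce^{-c\min m_j}$, with $C,c>0$ independent of the $m_j$.

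Conversely, {\rm(F)} and {\rm(S)} hold whenever $X$ is a uniform limit on $M$ of complete FTC surfaces on $\Sigma$ whose ends outside $M$ are embedded planar.}
\end{quote}

Both conditions are automatic if $E=\emptyset$ and $\Sigma\setminus M$ is connected. Hence {\em every compact orientable minimal surface with boundary is a uniform limit of complete minimal surfaces of FTC with only embedded planar ends}. If (F) fails, one catenoidal end in each offending $W_j$ is enough (Corollary \ref{co:basic}). The range $n\ge5$ in (iii) is optimal, since transverse self-intersections in $\R^3$ and $\R^4$ are stable. The exponential order of the error is also optimal (Remark \ref{re:sharp}).

The set $E'$ cannot be fixed in advance, as the forms $\Phi_Y$ would then lie in a finite-dimensional space. If high multiplicity is allowed, the ends can be prescribed exactly, and we obtain a positive answer to the question in \cite{AL}.

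\begin{quote}
{\bf Theorem II (Approximation by embeddings).} {\em Let $n\ge5$ and $X\in\cM(M,E)$. Let $\Lambda,k,\epsilon$ be as above, with $X|_\Lambda$ injective. Let $P\subset\Sigma\setminus M$ be a finite set meeting every $W_j$, and let $q:H_1(\Sigma\setminus(E\cup P),\Z)\to\R^n$ be a homomorphism extending $p_X$. Then there is an embedding $Y\in\cM(\Sigma,E\cup P)$ with $p_Y=q$ which satisfies {\rm(ii)}.}
\end{quote}

Every compact Riemann surface is known to have conformal Willmore immersions into $\R^4$ (see the introduction of \cite{LS}). Our method gives them in $\R^3$, with an explicit bound.

\begin{quote}
{\bf Theorem III (Existence).} {\em For every compact Riemann surface $\Sigma$ of genus $g$, every spin structure on $\Sigma$ and every $m\ge64g+52$, there is a complete conformal minimal immersion into $\R^3$ of $\Sigma$ minus $m$ points, with $m$ embedded planar ends and zero flux, which induces that spin structure. Consequently, every regular homotopy class of immersions $\Sigma\to\R^3$ contains a conformal Willmore immersion with $\int H^2\,dA=4\pi m$.}
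\end{quote}

Linear growth in $g$ is necessary (Remark \ref{re:sharp}). We do not claim that the constant $64$ is sharp.

The proof uses several known ideas. Periods are controlled by finite-dimensional deformations, as in \cite{Lo,AF}, and the embeddings come from transversality for the difference map, as in \cite{AFL}. Treating periods as quadrics in spinors, and planar ends as linear conditions on them, follows \cite{Pi,KS}. Viewing planar ends as transverse intersections with the cone at infinity is due to Bryant \cite{Br1,Br2}. There are two new ingredients. The first is a uniform lower bound for the rank of the period quadrics. The second is a lemma which splits a generic pole of order $2N$ of $\Phi_X$ into $4N-4$ embedded planar ends without changing $\Sigma$ or the periods.

Section \ref{sec:pre} contains the facts on Riemann surfaces that we need, including the rank bound. Section \ref{sec:rep} describes the Weierstrass data and their behaviour under complex inversion. The theorems are proved in Section \ref{sec:app}. Non-orientable surfaces and surfaces of infinite topology are not considered.

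\section{Preliminaries on Riemann surfaces}\label{sec:pre}

Divisors are written additively, and a finite set is identified with its reduced divisor. We denote by $K$ the canonical bundle of $\Sigma$, and by $H^0(L(D))$ the space of meromorphic sections $s$ of a line bundle $L$ with $(s)+D\ge0$. Recall that $H^1(L(D))=0$ if $\deg L(D)>2g-2$. If $B\ge0$ and $H^1(L(D-B))=0$, the jets along $B$ of sections of $L(D)$ can be prescribed. We fix a nonempty set $P=\{p_1,\dots,p_r\}\subset\Sigma$. Homology has complex coefficients unless stated otherwise.

\subsection{Periods on compact Riemann surfaces}

\begin{lemma}\label{le:derham}
Let $D'=\sum d_jp_j$ with all $d_j\ge1$, let $B\ge0$ be a divisor on $\Sigma\setminus P$, and let $\Lambda'\subset\Sigma\setminus P$ be finite. If
\[\deg D'-2\deg B-\#\Lambda'-r>2g-2,\]
then every linear functional on $H_1(\Sigma\setminus P,\Lambda')$ is given by integrating a form in $H^0(K(D'-B))$.
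\end{lemma}

\begin{proof}
The forms in $H^0(K(D'))$ without periods on $\Sigma\setminus P$ are the $df$ with $f\in H^0(\cO(D'-P))$. By Riemann--Roch, the period map therefore has rank
\[(\deg D'+g-1)-(\deg D'-r-g)=2g+r-1=\dim H_1(\Sigma\setminus P).\]
So some $\alpha\in H^0(K(D'))$ has the required periods on closed curves. We want $\alpha+df$ to vanish on $B$ and to have the required integrals between points of $\Lambda'$. For this it suffices to prescribe the jet of $f\in H^0(\cO(D'-P))$ along a divisor of degree at most $2\deg B+\#\Lambda'$, which the hypothesis allows.
\end{proof}

Now let $L$ be a line bundle, and let $\lambda$ be a meromorphic section of $K\otimes L^{-2}$ with no zeros or poles on $P$. Let $Z\ge0$ be a divisor on $\Sigma\setminus P$ with $2Z+(\lambda)\ge0$, and let $\Lambda_0\subset\Sigma\setminus P$ be finite. We write
\[D=\sum N_jp_j,\qquad N=\min N_j\ge1.\]

\begin{lemma}[Rank of the period quadrics]\label{le:rank}
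There is a constant $C$ such that, for every $D$, all $x,y\in\Sigma\setminus P$ and every nonzero $\gamma\in H_1(\Sigma\setminus P,\Lambda_0\cup\{x,y\})$, the pairing
\[H^0(L(D-Z))\times H^0(L(D-4P-Z-x))\to\C,\qquad (s,t)\mapsto\int_\gamma\lambda st,\]
has rank at least $N-C$. If $r=1$, $L^2=K$, $\lambda=1$, $\deg Z\le3$ and $\gamma\in H_1(\Sigma\setminus P)$, one may take $C=4g+13$.
\end{lemma}

\begin{proof}
Suppose that the rank $\rho$ is less than $N-C$. Put $a=\rho+g+\deg Z-\deg L$, so that $a\le N$ if $C$ is large. The bundle $L(ap_1-Z)$ has degree $\rho+g$, hence at least $\rho+1$ independent sections. Thus it has a section $s\ne0$ which pairs to zero with every $t$.

Write the zero divisor of $s$ in this bundle as $B'+B''$, with $B''$ supported on $P$ and $B'$ off $P$. Its degree is $\rho+g$. As $t$ varies, the forms $\lambda st$ fill $H^0(K(D'-B))$, where
\[D'=D-4P+ap_1-B'',\qquad B=B'+2Z+(\lambda)+x.\]
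The coefficients of $D'$ and the number $\deg D'-2\deg B$ are at least $N-\rho-C_0$, where $C_0$ does not depend on $D,x,y,\gamma$. If $C$ is large, Lemma \ref{le:derham} gives such a form with nonzero integral over $\gamma$. This is a contradiction.

In the special case put $e=\deg Z$. Then $a=\rho+1+e$, $\deg D'\ge N-g-3+e$, and
\[\deg D'-2\deg B-1=N-\rho-2g-3e-6+\deg B''.\]
If $\rho<N-4g-13$, then $a\le N$, $\deg D'\ge1$, and the last expression exceeds $2g-2$. So Lemma \ref{le:derham} applies with $\Lambda'=\emptyset$.
\end{proof}

\subsection{Approximation and general position}

We shall use the following theorem of Bishop and Royden \cite{Bi,Ro} (see also \cite[Theorem 2.1]{Lo}). If $\mathcal G\subset\Sigma\setminus P$ is a finite graph and every component of $\Sigma\setminus\mathcal G$ meets $P$, then each continuous function on $\mathcal G$ is a uniform limit of meromorphic functions with poles in $P$.

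We also need a Bernstein--Walsh estimate. We include its standard proof.

\begin{lemma}\label{le:bw}
Let $M\subset\Sigma\setminus P$ be a region such that each component $W_j$ of $\Sigma\setminus M$ contains exactly one point $p_j$ of $P$. Let $A$ be the support of $Z$, and let $s^*$ be a meromorphic section of $L$ near $M\cup A$ with poles only in $A$. Then there are $C,c>0$ with the following property. For all large $N$ there is a meromorphic section $s$ of $L$ on $\Sigma$, with poles only in $A\cup P$ and of order at most $N$ on $P$, such that $s-s^*$ is a holomorphic section of $L(-Z)$ near $M\cup A$, of norm at most $Ce^{-cN}$ on $M$.
\end{lemma}

\begin{proof}
Let $G$ be zero on $M$ and equal on $W_j$ to the Green function with pole $p_j$. The weight $e^{-2G}$ defines a continuous metric of semipositive curvature on $\cO(P)$. Choose $\delta>0$ so that $s^*$ is defined on $\{G\le3\delta\}$. Choose a cut-off function $\chi$, supported in the domain of $s^*$ and off $P$, with $\chi=1$ near $\{G\le2\delta\}\cup A$. Fix $N_0$ and a positively curved metric on $L(N_0P-Z)\otimes K^{-1}$.

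H\"ormander's estimate \cite{De} gives a smooth section $f$ of $L(NP-Z)$ with $\bar\partial f=s^*\bar\partial\chi$ and
\[\int|f|^2e^{-2(N-N_0)G}\le C\int|s^*\bar\partial\chi|^2e^{-2(N-N_0)G}\le C'e^{-4\delta N}.\]
On $\{G<\delta\}$ the section $f$ is holomorphic and has $L^2$ norm $O(e^{-\delta N})$. Take $s=\chi s^*-f$.
\end{proof}

Finally, we record the form of transversality that will be used.

\begin{lemma}\label{le:sard}
Let $\cS,T,\mathcal Y$ be manifolds, and let $H$ be a smooth map from an open subset of $\cS\times T$ to $\mathcal Y$. Let $\mathcal B\subset\mathcal Y$ be a countable union of submanifolds of real codimension greater than $\dim_\R T$. Suppose that, for almost every $s$, the derivative $\partial_sH$ is onto at all points $(s,\tau)\in H^{-1}(\mathcal B)$. Then $H(s,\cdot)$ misses $\mathcal B$ for almost every $s$.
\end{lemma}

\begin{proof}
In the open set where $\partial_sH$ is onto, $H^{-1}(\mathcal B)$ is a countable union of submanifolds of dimension less than $\dim\cS$. Its projection to $\cS$ is a null set.
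\end{proof}

\section{Analytic representations of minimal surfaces}\label{sec:rep}

\subsection{A quadratic representation}

For $w=(u,v)\in\C\times\C^{n-2}$ put
\[Q(w)=\big(u^2-\la v,v\ra,\ i(u^2+\la v,v\ra),\ 2uv\big)\in\C^n.\]
This vector is null, and $Q^{-1}(0)=\{u=\la v,v\ra=0\}$ has complex codimension two. On $\{u\ne0\}$, the map $Q$ is a double covering of the set of null vectors $\zeta$ with $\zeta_1-i\zeta_2\ne0$. There $dQ_w$ is injective with image $Q(w)^\perp$. Consequently,
\begin{equation}\label{eq:ann}
\text{if $u\ne0$, then }\ \la a,dQ_w(\cdot)\ra=0\iff a\in\C\,Q(w).
\end{equation}

For $n=3$, $Q$ is the spinor representation, and $\C^2\setminus\{0\}$ is the universal cover of the punctured null cone. Hence (S) has one obstruction $o_j\in\Z_2$ for each $W_j$, which depends only on the homotopy class of $\Phi_X$ along $\partial W_j$. For a null form that extends meromorphically and without zeros to $W_j$, the obstruction is the parity of the total order of its poles there.

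Let $L,\lambda,Z,\Lambda_0,D$ be as in Lemma \ref{le:rank}. Assume that the support $A$ of $Z$ contains $\Lambda_0$ and the support of $(\lambda)$. If $w$ is a meromorphic section of $L^{\oplus(n-1)}$, then $\Phi_w=\lambda Q(w)$ is a null $1$-form. Near a point off the support of $(\lambda)$ we always trivialize $L$ so that $\lambda=dz$.

\begin{definition}
We call $w$ {\em admissible} if it is holomorphic off $A\cup P$, has a pole of order at most $N_j$ at $p_j$, and $\lambda\,dQ_w(\delta)$ is holomorphic at $A$ for all local holomorphic sections $\delta$ of $L(-Z)^{\oplus(n-1)}$. The pole at $p_j$ is {\em generic} if
\[w=z^{-N_j}(u_0+u_1z+\cdots,\ v_0+v_1z+\cdots),\qquad u_0\ne0,\quad \la u_0v_1-u_1v_0,u_0v_1-u_1v_0\ra\ne0.\]
\end{definition}

We set $\Gamma=H_1(\Sigma\setminus P,\Lambda_0)$ and $V(B)=H^0(L(D-B))^{\oplus(n-1)}$. The {\em periods} of $\delta\in V(Z)$ at an admissible $w$ are the integrals of $\lambda\,dQ_w(\delta)$, a form which is holomorphic on $\Sigma\setminus P$.

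\subsection{Inversion of a generic pole}

The complex inversion $\iota(\zeta)=\zeta/\la\zeta,\zeta\ra$ is a conformal involution of $\{\la\zeta,\zeta\ra\ne0\}$, so it preserves null curves. The inverse of $d\iota_\zeta$ is
\begin{equation}\label{eq:J}
J(\zeta)=\la\zeta,\zeta\ra I-2\zeta\zeta^{T}=O(|\zeta|^2).
\end{equation}
Suppose that $\wF$ is a holomorphic null immersion of a disc and that $\la\wF,\wF\ra$ has only simple zeros. Then $\iota\circ\wF$ has simple poles at these zeros and is a null immersion elsewhere. So $\re(\iota\circ\wF)$ is a minimal immersion with embedded planar ends.

A pole of high order becomes a branch point under inversion. The next lemma describes it. As usual, $H^\infty$ denotes bounded holomorphic functions.

\begin{lemma}\label{le:local}
Let $w$ have a generic pole of order $N\ge5$ at $z=0$, and suppose that $Q(w)\,dz$ has a meromorphic primitive $F$. Put $\wF=\iota\circ F$. On a small disc $\Delta$ about $0$ the following hold.
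\begin{enumerate}[\rm(a)]
\item $\wF$ is holomorphic, $\wF=O(z^{2N-3})$, and $\la\wF,\wF\ra$ vanishes only at $0$, to order $4N-4$. Moreover $\wF'=Q(\sigma)$ with $\sigma=z^{N-2}\hat\sigma$, where $\hat\sigma$ is holomorphic and its first component has no zeros.
\item For every $a\ne0$, the covector $\la a,dQ_\sigma(\cdot)\ra$ vanishes at $0$ to order at most $N-1$.
\item Let $\delta\in z^{4-N}H^\infty(\Delta)^{n-1}$, and suppose that $dQ_w(\delta)\,dz$ has no residue. Then there is $\tau\in z^NH^\infty(\Delta)^{n-1}$ such that
\[\frac{d}{dz}\Big(d\iota_{\wF}\int_0^zdQ_\sigma(\tau)\,dz\Big)=dQ_w(\delta).\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $\mu=2N-1$ and $Q(w)=z^{-\mu-1}(G_0+G_1z+\cdots)$. Nullity gives
\[\la G_0,G_0\ra=\la G_0,G_1\ra=0,\qquad 2\la G_0,G_2\ra=-\la G_1,G_1\ra.\]
A computation gives $\la G_1,G_1\ra=4\la u_0v_1-u_1v_0,u_0v_1-u_1v_0\ra\ne0$. In particular $G_0$ and $G_1$ are independent. Integrating,
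\[\la F,F\ra=z^{2-2\mu}\Big(\Big[\frac1{(\mu-1)^2}-\frac1{\mu(\mu-2)}\Big]\la G_1,G_1\ra+O(z)\Big),\]
and the leading coefficient is not zero. Since $\la\wF,\wF\ra=1/\la F,F\ra$, the first assertions follow.

We also get $\wF'=z^{2N-4}\widetilde G(z)$. Here $\widetilde G(0)$ is a nonzero multiple of $G_0$, and $\widetilde G'(0)$ is a nonzero multiple of $G_1$ modulo $G_0$. As $u_0\ne0$, we can write $\widetilde G=Q(\hat\sigma)$ with $\hat\sigma$ as stated.

(b) Suppose that $\la a,dQ_{\hat\sigma}\ra=O(z^2)$. By \eqref{eq:ann} we may take $a=\widetilde G(0)$. Differentiating the identity $\la\widetilde G,dQ_{\hat\sigma}\ra=0$ then gives $\la\widetilde G'(0),dQ_{\hat\sigma(0)}\ra=0$. By \eqref{eq:ann}, this contradicts the independence of $\widetilde G(0)$ and $\widetilde G'(0)$.

(c) Let $\xi=O(z^{5-2N})$ be a primitive of $dQ_w(\delta)$, and put $\tilde\xi=J(\wF)\xi$. By (a) and \eqref{eq:J}, $\tilde\xi=O(z^{2N-1})$. This $\tilde\xi$ is the derivative at $t=0$ of $\iota(F+t\xi)$. Since $\la F',\xi'\ra=0$ and $\iota$ is conformal, $\la\wF',\tilde\xi'\ra=0$. Hence $\tilde\xi'=z^{N-2}dQ_{\hat\sigma}(\tau)$ with $\tau\in z^NH^\infty(\Delta)^{n-1}$. Finally, $\tilde\xi(0)=0$ and $d\iota_{\wF}\tilde\xi=\xi$.
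\end{proof}

\section{Approximation by complete minimal surfaces with planar ends}\label{sec:app}

We first treat the case in which $M$ is connected and the $W_j$ are discs. Fix open sets $U_j\subset W_j$ and points $p_j\in U_j$, and put $P=\{p_1,\dots,p_r\}$.

\begin{theorem}\label{th:main}
In this situation, let $X\in\cM(M,E)$ be non-flat and satisfy {\rm(S)}, and let $\Lambda$ and $k$ be as in Theorem I. There are $C,c>0$ such that the following hold.
\begin{enumerate}[\rm(a)]
\item For all large $N_1,\dots,N_r$ there is $Y\in\cM(\Sigma,E\cup P)$ such that $\Phi_Y$ has a pole of order $2N_j$ at $p_j$ and $|Y-X|\le Ce^{-c\min N_j}$ on $M$.
\item If $X$ also satisfies {\rm(F)}, then for all large $m_1,\dots,m_r$ there is $Y\in\cM(\Sigma,E\cup E')$, where $E'$ consists of $m_j$ embedded planar ends in each $U_j$, such that $|Y-X|\le Ce^{-c\min m_j}$ on $M$.
\end{enumerate}
In both cases $Y$ has the flux of $X$ on $M\setminus E$, and $Y-X$ is harmonic on $M$ and vanishes to order $k$ on $E\cup\Lambda$. If $n\ge5$ and $X|_\Lambda$ is injective, $Y$ can be chosen to be an embedding.
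\end{theorem}

The proof has three phases.
\begin{enumerate}[(I)]
\item We construct a manifold $\cS$ of global data which approximate $X$ and have the correct periods.
\item We show that almost every point of $\cS$ is in general position. This proves (a).
\item We split the poles at $P$ into planar ends. This proves (b).
\end{enumerate}

\subsection{Proof of Theorem \ref{th:main}}

We may assume that $\Lambda\ne\emptyset$, and we put $\Lambda_0=E\cup\Lambda$. In case (b) write $m_j=4N_j-4+e_j$ with $0\le e_j\le3$. In case (a) put $e_j=0$. There are finitely many possibilities for $(e_j)$, so we may regard it as fixed. Constants will not depend on $D=\sum N_jp_j$.

\subsubsection{Global data with the correct periods}

Write $\Phi_X=(\phi_1,\dots,\phi_n)$ and $\omega=(\phi_1-i\phi_2)/2$. After a rotation and a slight enlargement of $M$, the form $\omega$ has no zeros on $\partial M$. Take a coordinate $z$ near $\overline W_j$ which vanishes at a point $x_j\in W_j\setminus\{p_j\}$. Near $\partial W_j$ we can write
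\[\omega=z^{\varepsilon_j}b_j^2\,dz,\qquad \varepsilon_j\in\{0,1\},\]
with $b_j$ holomorphic and without zeros. If $n=3$, condition (S) says that $\varepsilon_j=0$.

Let $L$ be the line bundle whose sections are given by functions $f$ near $M$ and $f_j$ near $\overline W_j$ with $f_j=b_jf$. Define $\lambda$ to be $\omega$ near $M$ and $z^{\varepsilon_j}dz$ near $\overline W_j$. This is a meromorphic section of $K\otimes L^{-2}$. We define local data $w^*$ as follows.
\begin{itemize}
\item Near $M$, let $w^*=(1,\phi_3/2\omega,\dots,\phi_n/2\omega)$. Then $\Phi_{w^*}=\Phi_X$.
\item If $\varepsilon_j=1$, so that $n\ge4$, choose null vectors $v_\pm\in\C^{n-2}$ with $\la v_+,v_-\ra=1$. Near $x_j$ let $w^*=(1,v_-/z+v_+)$. Then $\Phi_{w^*}$ is holomorphic and nonzero at $x_j$.
\item Choose $e_j$ further points in $U_j\setminus\{p_j,x_j\}$, the {\em extra ends}. In a coordinate centred at each of them let $w^*=(1/z,0)$. This defines an embedded planar end.
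\end{itemize}

Let $A$ consist of $\Lambda_0$, the zeros and poles of $\lambda$, and the poles of $w^*$. Put $Z=\kappa A$, with $\kappa$ so large that $\lambda\,dQ_{w^*}(\delta)$ and $\lambda Q(\delta)$ vanish to order $k$ on $A$ for all local sections $\delta$ of $L(-Z)^{\oplus(n-1)}$.

Let $\cA$ be the set of admissible $w$ for which $w-w^*$ is a holomorphic section of $L(-Z)^{\oplus(n-1)}$ near $A$. By Lemma \ref{le:bw}, for large $N$ it is a nonempty affine space over $V(Z)$. For $w\in\cA$, the form $\Phi_w-\Phi_{w^*}$ vanishes to order $k$ on $A$. Since $\Gamma=H_1(M,\Lambda_0)$, we can define
\[\cP(w)\in\Hom(\Gamma,\C^n),\qquad \cP(w)(\gamma)=\int_\gamma(\Phi_w-\Phi_X).\]
We write $\|w-w^*\|$ for the supremum norm on $M$ in $L(-Z)^{\oplus(n-1)}$, and we put $b=n\dim\Gamma$.

\begin{lemma}\label{le:S}
There are $C,c>0$ such that, for large $N$,
\[\cS=\{w\in\cA:\ \cP(w)=0,\ \|w-w^*\|<Ce^{-cN}\}\]
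is a nonempty complex submanifold of $\cA$ of codimension $b$.
\end{lemma}

\begin{proof}
We claim that $d\cP_{w^*}$ is onto when applied to global sections of $L(-Z)^{\oplus(n-1)}$ with poles in $P$. Choose a graph $\mathcal G\subset M^\circ$ which is a deformation retract of $\Sigma\setminus P$ and has the points of $\Lambda_0$ among its vertices. If the claim fails, a nonzero $\gamma\in\Gamma\otimes\C^n$ annihilates the image. Regard $\gamma$ as a chain on $\mathcal G$. Some edge has a coefficient $a\ne0$.

Fix a nonzero section $\delta_0$ of $L(-Z)$ with poles only in $P$. By the Bishop--Royden theorem, $\gamma$ also annihilates $\delta_0f$ for every continuous $f:\mathcal G\to\C^{n-1}$ supported in that edge. Hence $\la a,dQ_{w^*}\ra=0$ along the edge. By \eqref{eq:ann}, $\Phi_X$ is everywhere parallel to $a$, so $X$ is flat. This proves the claim.

Fix a $b$-dimensional space $V_0$ of such sections on which $d\cP_{w^*}$ is an isomorphism. For large $N$ we have $V_0\subset V(Z)$. Lemma \ref{le:bw} gives $w\in\cA$ with $\|w-w^*\|=O(e^{-cN})$. The implicit function theorem, applied to sections over $M$, gives $\delta\in V_0$ of norm $O(e^{-cN})$ with $\cP(w+\delta)=0$. Finally, $d\cP|_{V_0}$ remains onto near $w^*$.
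\end{proof}

Fix $x_*\in\Lambda$. For $w\in\cS$ the map
\[Y_w=X(x_*)+\re\int_{x_*}\Phi_w\]
is well defined off the poles of $\Phi_w$, because $\Phi_w$ has no residue at the extra ends. It has the flux of $X$ on $M\setminus E$. The difference $Y_w-X$ is harmonic and $O(e^{-cN})$ on $M$, and it vanishes to order $k$ on $\Lambda_0$.

\subsubsection{General position}

Let $a\in\C^n$ be a unit vector, and let $z$ be a coordinate centred at a point of $E$. The covector
\begin{equation}\label{eq:cov}
z^\kappa\la a,\lambda\,dQ_w(\cdot)\ra/dz
\end{equation}
is holomorphic. For $w=w^*$ it is not identically zero, since $X$ is not flat. The order of vanishing is upper semicontinuous in $(a,w)$. Hence there is $d$, independent of $D$, such that \eqref{eq:cov} vanishes to order at most $d$ for all unit $a$, all points of $E$ and all $w\in\cS$, once $N$ is large. Put $Z'=Z+(d+1)E$. We take $N\ge5$ so large that $\deg L(D-4P-Z')>2g$.

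\begin{definition}
A section $w\in\cS$ is {\em regular} if, for all $x,y\in\Sigma\setminus P$, the period map at $w$,
\[V(4P+Z'+x)\to\Hom\big(H_1(\Sigma\setminus P,\Lambda_0\cup\{x,y\}),\C^n\big),\]
is onto.
\end{definition}

\begin{lemma}\label{le:generic}
If $N$ is large, almost every $w\in\cS$ has the following properties: $w$ is regular, its poles at $P$ are generic, and $\Phi_w$ has no zeros. If $n\ge5$ and $X|_\Lambda$ is injective, then $Y_w$ is also injective for almost every $w\in\cS$.
\end{lemma}

\begin{proof}
Suppose that $w=(u,v)$ is not regular. Then there are $x,y$ and classes $\gamma=(\gamma_1,\dots,\gamma_n)\ne0$ such that
\begin{equation}\label{eq:bad}
\int_{\gamma_1+i\gamma_2}\!\!\lambda u\dot u+\int_{-\gamma_1+i\gamma_2}\!\!\lambda\la v,\dot v\ra+\sum_{l=3}^n\int_{\gamma_l}\lambda(u\dot v_l+v_l\dot u)=0
\end{equation}
for all $(\dot u,\dot v)\in V(4P+Z'+x)$. Here the components of $v$ are indexed by $l=3,\dots,n$.

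For fixed $(x,y,\gamma)$, this is a system of affine equations in $w\in\cA$. One of the classes $\pm\gamma_1+i\gamma_2,\gamma_3,\dots,\gamma_n$ is nonzero. By Lemma \ref{le:rank}, applied with $Z'$, the corresponding block of the system has rank at least $N-C$.

The triples $(x,y,\gamma)$ range over countably many complex manifolds of dimension at most $b+2n+2$, and \eqref{eq:bad} depends holomorphically on them. So the non-regular $w$ lie in the projection of countably many analytic sets of dimension at most
\[\dim\cA-(N-C)+b+2n+2.\]
For large $N$ this is less than $\dim\cS=\dim\cA-b$. Thus almost every $w\in\cS$ is regular.

Let $w$ be regular. Any $\delta\in V(Z)$ can be made tangent to $\cS$ by adding an element of $V(4P+Z'+x)$. This changes neither $\delta(x)$ nor the first two Laurent coefficients of $\delta$ at $P$. Hence these coefficients define a submersion on $\cS$ at $w$, and so does the value at any $x\notin A\cup P$.

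Apply Lemma \ref{le:sard}, first with $T$ a point and then with $T$ a chart in $\Sigma\setminus(A\cup P)$. It shows that almost every $w$ has generic poles and avoids $Q^{-1}(0)$ off $A\cup P$. At points of $A$ the form $\Phi_w$ is nonzero by construction.

Finally, let $x\ne y$ be points of the domain of $Y_w$, not both in $\Lambda_0$. The class of a path from $y$ to $x$ does not belong to $\Gamma$. By regularity, the derivative of $Y_w(x)-Y_w(y)$ along $\cS$ is onto $\R^n$. If $n\ge5$, Lemma \ref{le:sard} applies, since $\dim_\R T=4<n$. Pairs of points of $\Lambda$ are separated by hypothesis.
\end{proof}

A proper injective immersion is an embedding, so Theorem \ref{th:main}(a) is proved.

\subsubsection{Splitting the poles}

The next lemma is stated for an arbitrary admissible section, since we shall use it again for Theorem III. Choose disjoint coordinate discs $\Delta_j=\{|z|<1\}$ centred at the $p_j$, small enough for Lemma \ref{le:local} to hold on a neighbourhood of their closures, and away from $A$. We also require the first component of the section to have no zeros on these closures. Put
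\[R_j=\{\tfrac12<|z|<1\}\subset\Delta_j,\qquad \Omega=\Sigma\setminus\bigcup_j\{|z|\le\tfrac12\}.\]
Then $\Gamma=H_1(\Omega,\Lambda_0)$.

\begin{lemma}[Splitting]\label{le:split}
Let $w_0$ be admissible, with generic poles of orders $N_j\ge5$. Suppose that $\Phi_{w_0}$ has no zeros, and no residues at $P$. Suppose also that $H^1(L(D-4P-Z))=0$ and that the period map $V(4P+Z)\to\Hom(\Gamma,\C^n)$ at $w_0$ is onto.

Then there are a finite-dimensional complex manifold $\cT$, a point $t_0\in\cT$, and meromorphic null forms $\Phi_t$ on $\Sigma$, $t\in\cT$, with $\Phi_{t_0}=\Phi_{w_0}$ and the following properties.
\begin{enumerate}[\rm(1)]
\item On $\Omega$ we have $\Phi_t=\Phi_{w_t}$, where $w_t-w_0$ is a bounded holomorphic section of $L(-Z)^{\oplus(n-1)}$. The form $\Phi_t-\Phi_{t_0}$ has zero integrals on $\Gamma$.
\item On $\Delta_j$ we have $\Phi_t=d(\iota\circ\wF_{j,t})$, where $\wF_{j,t}=c_{j,t}+\int_0^zQ(\sigma_{j,t})\,dz$ and $\sigma_{j,t}\in H^\infty(\Delta_j)^{n-1}$. The data $w_t,c_{j,t},\sigma_{j,t}$ are holomorphic in $t$.
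\item The $c_{j,t}$ and the $(N_j-1)$-jets of the $\sigma_{j,t}$ at $0$, for all $j$ together, define a submersion on $\cT$ at $t_0$.
\item Every $\delta\in V(4P+Z)$ with zero periods on $\Gamma$ is the derivative of $w_t$ along some vector in $T_{t_0}\cT$.
\item For almost every $t$ near $t_0$, the form $\Phi_t$ has no zeros and has exactly $4N_j-4$ poles in $\Delta_j$, all double and without residue.
\end{enumerate}
\end{lemma}

\begin{proof}
We match outer and inner data along the annuli $R_j$. All the Banach manifolds below are germs at their base points.

Let $\mathcal Z$ be the set of $y=(y_j)\in\bigoplus_jH^\infty(R_j)^{n-1}$ near $w_0$ such that $\oint Q(y_j)\,dz=0$ for each $j$. The direction of $Q(w_0)$ is not constant on $R_j$. So by \eqref{eq:ann} these equations are submersive, and $\mathcal Z$ is a manifold.

Let $\mathcal E$ be the set of sections $w$ over $\Omega$ near $w_0$ which have the properties in (1). It is a manifold by the hypothesis on periods. Restriction to the annuli maps $\mathcal E$ into $\mathcal Z$, because the circles $|z|=3/4$ are cycles in $\Omega$.

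Let $\mathcal I=\bigoplus_j(\C^n\oplus H^\infty(\Delta_j)^{n-1})$, with the base point $(0,\sigma_j)_j$ given by Lemma \ref{le:local}. For $(c,\sigma)$ near $(0,\sigma_j)$ put $\wF=c+\int_0^zQ(\sigma)\,dz$. On $R_j$, the null vector $(\iota\circ\wF)'=d\iota_{\wF}Q(\sigma)$ is uniformly close to $Q(w_0)$. It therefore equals $Q(y_j)$ for a unique $y_j$ close to $w_0$. This defines a holomorphic map $\Psi:\mathcal I\to\mathcal Z$.

We claim that every $\eta\in T_{w_0}\mathcal Z$ can be written as
\begin{equation}\label{eq:trans}
\eta=\delta-d\Psi\big((0,\tau_j)_j\big),\qquad \delta\in T_{w_0}\mathcal E,\quad \tau_j\in z^{N_j}H^\infty(\Delta_j)^{n-1}.
\end{equation}
Since $H^1(L(D-4P-Z))=0$, we can solve the Cousin problem $\eta=\delta-\delta_j$ on $R_j$. Here $\delta$ is a section of $L(-Z)^{\oplus(n-1)}$ over $\Omega$, and $z^{N_j-4}\delta_j$ is holomorphic on $\Delta_j$. Both are bounded, because $\eta$ is bounded and each edge of $R_j$ is interior to $\Omega$ or to $\Delta_j$.

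Add the same element of $V(4P+Z)$ to $\delta$ and to all $\delta_j$, so as to achieve $\delta\in T_{w_0}\mathcal E$. Then both $\delta$ and $\eta$ are tangent to $\mathcal Z$, so $dQ_{w_0}(\delta_j)\,dz$ has no residue. Lemma \ref{le:local}(c) now gives $\tau_j$ and proves \eqref{eq:trans}.

Thus the maps $\mathcal E\to\mathcal Z$ and $\Psi$ are transverse. The space of triples $(\delta,\dot c,\dot\sigma)$ with $\delta\in T_{w_0}\mathcal E$ and $\delta=d\Psi(\dot c,\dot\sigma)$ on the annuli is finite-dimensional. Indeed, such a $\delta$ continues meromorphically to $\Sigma$ with poles of bounded order at $P$, and it determines $(\dot c,\dot\sigma)$ up to the constants of integration. By the implicit function theorem, the fibre product $\cT=\mathcal E\times_{\mathcal Z}\mathcal I$ is a finite-dimensional manifold with this tangent space. Its points define forms $\Phi_t$ satisfying (1) and (2).

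Given any $(\dot c,\dot\sigma)$, apply \eqref{eq:trans} to $\eta=d\Psi(\dot c,\dot\sigma)$. Then $(\delta,\dot c,\dot\sigma+\tau)$ is tangent to $\cT$, which proves (3). Property (4) follows from Lemma \ref{le:local}(c).

It remains to prove (5). By (3), the map $(t,z)\mapsto(\wF_{j,t}(z),\sigma_{j,t}(z))$ is submersive in $t$ near $(t_0,0)$. The algebraic set
\[\mathcal B=\{(\zeta,s):Q(s)=0\}\cup\{(\zeta,s):\la\zeta,\zeta\ra=\la\zeta,Q(s)\ra=0\}\subset\C^n\times\C^{n-1}\]
has complex codimension two. For $z$ outside a fixed small neighbourhood of $0$ and $t$ near $t_0$, the map misses $\mathcal B$ by Lemma \ref{le:local}(a). By Lemma \ref{le:sard}, for almost every $t$ near $t_0$ it misses $\mathcal B$ on all of $\Delta_j$.

For such $t$, the curve $\wF_{j,t}$ is an immersion and $\la\wF_{j,t},\wF_{j,t}\ra$ has only simple zeros. By Rouch\'e's theorem there are $4N_j-4$ of them. They are embedded planar ends, and $\Phi_t$ has no zeros on $\Delta_j$. On $\Omega$, the difference $\Phi_t-\Phi_{t_0}$ is holomorphic and uniformly small, so $\Phi_t$ has no zeros there either.
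\end{proof}

Assume now (F). Take $w_0\in\cS$ as in Lemma \ref{le:generic}, and take $\Delta_j\subset U_j$ away from $M$. By (F) and the residue theorem on $W_j$, the form $\Phi_{w_0}$ has no residue at $p_j$. Regularity gives the hypothesis on periods, so Lemma \ref{le:split} applies. Put
\[Y_t=X(x_*)+\re\int_{x_*}\Phi_t.\]
For almost every $t$ close to $t_0$, this immersion has $4N_j-4+e_j=m_j$ embedded planar ends in $U_j$. By (1), it satisfies all of Theorem \ref{th:main}(b) except possibly embeddedness.

To prove embeddedness we need a transversality statement which is uniform near the ends. It rests on the following lemma.

\begin{lemma}\label{le:moment}
Let $\varphi_\nu\to\varphi$ in $H^\infty(\Delta)^l$, where $\Delta$ is the unit disc and $\varphi$ vanishes at $0$ to order at most $d$. Let $x_\nu\ne y_\nu$ tend to $0$, and put $\ell_\nu(f)=\int_{y_\nu}^{x_\nu}\la\varphi_\nu,f\ra\,dz$ for $f\in H^\infty(\Delta)^l$. Then $\ell_\nu\ne0$ for large $\nu$. A subsequence of $\ell_\nu/\|\ell_\nu\|$ converges in norm to a nonzero functional which depends only on the $d$-jet of $f$ at $0$.
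\end{lemma}

\begin{proof}
Put $h=x_\nu-y_\nu$. Let $\beta_i$ be the Taylor coefficients of $\varphi_\nu$ at $y_\nu$, and let $\mu=\max_{i\le d}|\beta_i||h|^i$. For large $\nu$ we have $\mu\ge c|h|^d$. Hence, for $s\in[0,1]$,
\[\varphi_\nu(y_\nu+hs)/\mu=\pi_\nu(s)+O(|h|),\]
where $\pi_\nu$ is a polynomial of degree at most $d$ whose largest coefficient has norm one.

Such a polynomial is determined by its moments $\int_0^1\pi_\nu(s)s^i\,ds$, $i\le d$, so one of these is bounded away from zero. Testing $\ell_\nu$ on constant vectors times $(z-y_\nu)^i$ gives $\|\ell_\nu\|\ge c\mu|h|^{d+1}$. On the other hand, $|\ell_\nu(f)|\le C\mu|h|^{d+2}\|f\|$ if $f$ vanishes to order $d+1$ at $y_\nu$. So $\ell_\nu/\|\ell_\nu\|$ is within $O(|h|)$ of a linear functional of the $d$-jet at $y_\nu$ with bounded coefficients. A subsequence of these converges.
\end{proof}

\begin{lemma}\label{le:emb}
If $n\ge5$ and $X|_\Lambda$ is injective, then $Y_t$ is injective for almost every $t$ near $t_0$.
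\end{lemma}

\begin{proof}
A dot denotes the derivative along a vector $\dot t\in T_t\cT$. Since the periods of $\Phi_t$ do not depend on $t$, the function $\dot F=\int_{x_*}\dot\Phi_t$ is single-valued. It is holomorphic on $\Omega$ and vanishes on $\Lambda_0$. On $\Delta_j$ it has the form
\begin{equation}\label{eq:Fdot}
\dot F=d\iota_{\wF_{j,t}}\,\dot{\wF}_j+\chi_j,
\end{equation}
where $\chi_j$ is a constant vector and $|\chi_j|\le C|\dot t|$.

By Lemma \ref{le:sard}, it suffices to prove the following for $t$ near $t_0$: whenever $x\ne y$ and $Y_t(x)=Y_t(y)$, the linear map $\dot t\mapsto\dot F(x)-\dot F(y)$ is onto $\C^n$. Suppose that this fails along a sequence $(t_\nu,x_\nu,y_\nu)\to(t_0,x_0,y_0)$. Up to exchanging $x$ and $y$, there are five cases.

{\em Case 1: $x_0\ne y_0$ lie off $P$ and are not both in $\Lambda_0$.} By the regularity of $w_0$ and Lemma \ref{le:split}(4), the map is onto at the limit. Hence it is onto for large $\nu$.

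{\em Case 2: $x_0\ne y_0$ lie in $\Lambda_0$ and are not both in $E$, or $x_0=y_0\notin E\cup P$.} Here $Y_{t_\nu}(x_\nu)\ne Y_{t_\nu}(y_\nu)$ for large $\nu$. In the first situation this follows from the injectivity of $X|_\Lambda$, or from properness at the end. In the second, $x_0$ is an ordinary point or an extra end. Then $Y_t$ is injective on a fixed neighbourhood of $x_0$ in its domain, for all $t$ near $t_0$.

{\em Case 3: $x_0=p_j\ne y_0$.} If $y_0=p_i$, restrict to the vectors $\dot t$ with $\dot{\wF}_i(y_\nu)=0$. By Lemma \ref{le:split}(3), these subspaces converge to $\{\dot c_i=0\}$, on which $\dot c_j$ is still arbitrary. If $y_0\notin P$, make no restriction. In both situations $|\dot F(y_\nu)|\le C|\dot t|$. By \eqref{eq:J} and \eqref{eq:Fdot},
\[J(\wF_{j,t_\nu}(x_\nu))\big(\dot F(x_\nu)-\dot F(y_\nu)\big)=\dot{\wF}_j(x_\nu)+o(1)|\dot t|.\]
The right side tends to $\dot c_j$, so the map is onto for large $\nu$.

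{\em Case 4: $x_0=y_0=p_j$.} Restrict to the vectors $\dot t$ with $\dot{\wF}_j(y_\nu)=0$. By \eqref{eq:Fdot}, the map is then an invertible matrix times $\int_{y_\nu}^{x_\nu}dQ_{\sigma_{j,t_\nu}}(\dot\sigma_j)\,dz$. Choose unit vectors $a_\nu$ annihilating this integral, and pass to a convergent subsequence. Lemmas \ref{le:local}(b) and \ref{le:moment} give a nonzero functional of the $(N_j-1)$-jet of $\dot\sigma_j$ which vanishes on $\{\dot c_j=0\}\subset T_{t_0}\cT$. This contradicts Lemma \ref{le:split}(3).

{\em Case 5: $x_0,y_0\in E$.} Since $\dot F$ vanishes on $E$, the difference $\dot F(x_\nu)-\dot F(y_\nu)$ is an integral of $\lambda\,dQ_{w_t}(\dot w)$ over short segments. If $x_0=y_0$ there is one segment, from $y_\nu$ to $x_\nu$. Otherwise there are two, from $x_0$ to $x_\nu$ and from $y_\nu$ to $y_0$.

Choose a convergent sequence of unit annihilators $a_\nu$. Apply Lemma \ref{le:moment} on each segment to the covector \eqref{eq:cov}, with $f=\dot w/z^\kappa$, and divide by the largest of the norms. In the limit we obtain a nonzero functional of the $d$-jets of $\dot w/z^\kappa$ on $E$ which vanishes on $T_{t_0}\cT$.

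But these jets can be prescribed by an element of $V(4P+Z)$. By regularity, its periods can then be cancelled by an element of $V(4P+Z')$, which leaves the jets unchanged. This contradicts Lemma \ref{le:split}(4).
\end{proof}

The proof of Theorem \ref{th:main} is complete.

\subsection{General version of the approximation theorem}

An arbitrary region is reduced to the case above by the following result, due to L\'opez \cite{Lo} for $n=3$ and $\Lambda=\emptyset$.

\begin{theorem}[Alarc\'on--L\'opez {\cite[Theorems 1.2 and 6.1]{AL}}]\label{th:AL}
Let $X\in\cM(M,E)$, and let $P\subset\Sigma\setminus M$ be a nonempty finite set meeting every component of $\Sigma\setminus M$. Let $q:H_1(\Sigma\setminus(E\cup P),\Z)\to\R^n$ be a homomorphism extending $p_X$. For any $\Lambda,k,\epsilon$ there is $Y\in\cM(\Sigma,E\cup P)$ with $p_Y=q$ which satisfies {\rm(ii)} of Theorem I.
\end{theorem}

\begin{proof}[Proof of Theorems I and II]
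In Theorem I, choose $p_j\in U_j$, put $P=\{p_1,\dots,p_r\}$, and pull $q$ back to $\Sigma\setminus(E\cup P)$. In Theorem II, $P$ and $q$ are given.

Enlarge $M$ slightly, and add to it a small disjoint disc off $P$ on which $X$ is defined to be any non-flat minimal disc. Theorem \ref{th:AL} gives a non-flat $Y_1\in\cM(\Sigma,E\cup P)$ with flux $q$ which interpolates $X$ and is as close to it as we wish. Let $M'\supset M$ be the complement of small disjoint open discs about the points of $P$. Theorem II follows by applying Theorem \ref{th:main}(a) to $Y_1|_{M'}$.

In Theorem I, take these discs inside the $U_j$. The immersion $Y_1|_{M'}$ satisfies (F), since $q$ vanishes on small loops about the $p_j$. If $n=3$, then $\Phi_{Y_1}$ is close to $\Phi_X$ along $\partial W_j$, so the two forms have the same obstruction $o_j=0$. Hence the pole of $\Phi_{Y_1}$ at $p_j$ has even order, and $Y_1|_{M'}$ satisfies (S). Theorem \ref{th:main}(b) now gives (i)--(iii). The statement on the rate is Theorem \ref{th:main}(b) applied to $X$ itself.

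For the converse, shrink $M$ slightly, so that $\Phi_Y\to\Phi_X$ uniformly on $\partial M$. The poles of $\Phi_Y$ in $W_j$ have even order and no residue. So the flux of $Y$ along $\partial W_j$ vanishes, and so does $o_j$ if $n=3$. Both properties pass to the limit.
\end{proof}

\begin{corollary}\label{co:basic}
\begin{enumerate}[\rm(a)]
\item Every connected compact orientable minimal surface with nonempty boundary in $\R^n$, extending beyond its boundary, is a uniform limit of complete minimal surfaces of FTC with only embedded planar ends. They can be chosen embedded if $n\ge5$.
\item If $X\in\cM(M,E)$ satisfies {\rm(S)}, then {\rm(ii)} and {\rm(iii)} of Theorem I hold for a surface whose new ends are embedded planar, except for one catenoidal end in each $W_j$ with $p_X(\partial W_j)\ne0$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Let $\Sigma$ be the double of a slightly larger bordered surface. Then $E=\emptyset$ and $\Sigma\setminus M$ is connected. Condition (F) holds because $\partial M$ bounds $M$. For $n=3$, the single obstruction $o_1$ is the obstruction to the existence of a nowhere vanishing continuous null $(1,0)$-form on $\Sigma$. Such a form exists: if $L^2=K$, then $L\oplus L$ has real rank four and so has a nowhere vanishing continuous section.

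(b) In each such $W_j$ add to $M$ a small punctured disc carrying the end of a catenoid, with the flux needed to restore (F). The new pole is double, so (S) still holds. Apply Theorem I.
\end{proof}

\subsection{Planar ends on a given Riemann surface}

\begin{proof}[Proof of Theorem III]
Let $n=3$, and let $L$, with $L^2=K$ and $\lambda=1$, be the given spin structure. Write $m=4N-4+e$ with $0\le e\le3$, so that $N\ge16g+14$. Choose $P=\{p\}$ and a set $A\subset\Sigma\setminus P$ of $e$ points. Put $D=Np$, $Z=A$ and $\Lambda_0=\emptyset$.

Let $\cA$ be the vector space of those $w\in H^0(L(Np+A))^{\oplus2}$ whose Laurent series at the points of $A$ have no constant term. Each $w\in\cA$ is admissible. The form $\Phi_w$ has no residues on $A$, and hence none at $p$. The vanishing of all periods of $\Phi_w$ amounts to $6g$ homogeneous quadratic equations. Their zero set $\cS$ contains $0$, and each of its components has codimension at most $6g$.

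Call $w$ bad if, for some $x\ne p$, the period map $V(4p+Z+x)\to\Hom(\Gamma,\C^3)$ at $w$ is not onto. If $g=0$, no $w$ is bad. Otherwise a bad $w$ satisfies \eqref{eq:bad} for some $x$ and some $[\gamma]\in\mathbb P(\Gamma\otimes\C^3)$. These pairs form a family of dimension $6g$. By Lemma \ref{le:rank}, each pair imposes at least $N-4g-13$ independent conditions. So the bad set has codimension at least $N-10g-13>6g$.

Hence $\cS$ contains a point that is not bad. Near it $\cS$ is a manifold, almost all of whose points are not bad. Argue as in Lemma \ref{le:generic}, and note that the polar coefficients on $A$ can be prescribed in $\cA$, since $H^1(L(Np-A))=0$. We obtain $w_0\in\cS$ which is not bad, has a generic pole at $p$ and a pole at each point of $A$, and has no zeros.

Lemma \ref{le:split} now gives an exact meromorphic null form without zeros, with $4N-4+e=m$ poles, all of them double. The real part $Y$ of its primitive is the required immersion. The spin structure induced by $Y$ extends over the ends and agrees with $L$ outside a disc, so it is $L$.

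By \cite{Br1}, the inversion of $Y$ in a sphere centred off the surface extends to a smooth conformal Willmore immersion of $\Sigma$ with $\int H^2dA=4\pi m$. The regular homotopy class of an immersion is determined by the quadratic form on $H_1(\Sigma,\Z_2)$ associated with its spin structure \cite{Pk}, \cite[Theorem 6]{KS}. This form is given by linking numbers modulo two, which the inversion preserves. As $L$ varies, we obtain every class.
\end{proof}

\begin{remark}\label{re:sharp}
Both quantitative statements have the correct order.

(1) Let $g\ge2$, and let $\lambda_1$ be the first eigenvalue of the hyperbolic metric of $\Sigma$. By Li and Yau \cite{LY}, every conformal immersion of $\Sigma$ satisfies $\int H^2dA\ge2\pi\lambda_1(g-1)$. So the number of embedded planar ends is at least $\lambda_1(g-1)/2$. There are surfaces with $g\to\infty$ and $\lambda_1\to1/4$ \cite{HM}, and on these at least $(1/8-o(1))g$ ends are needed.

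(2) In Theorem \ref{th:main}(b), let the $U_j$ be small discs and take $m_j=m$ for all $j$. Suppose that there were solutions $Y_m$ with $(\sup_M|Y_m-X|)^{1/m}\to0$. The form $\Phi_{Y_{m+1}}-\Phi_{Y_m}$ has $O(m)$ poles, all in $\bigcup U_j$. Apply the maximum principle with the Green function of the complement of a small disc in $M^\circ$. On each compact subset of $\Sigma\setminus\bigcup\overline U_j$, it bounds this form by $C^m$ times its maximum on that disc. The series of these forms therefore converges, and $X$ continues harmonically to $\Sigma\setminus(E\cup\bigcup\overline U_j)$. For any $X$ without such a continuation, a superexponential rate is impossible.
\end{remark}

\end{document}
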